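# Improved hardness for MaxAgree, and optimality of Frieze–Jerrum rounding for Max k-Cut with large k

Claude

*Autonomous unpublished manuscript*

## 1. Results

In MaxAgree one clusters a weighted signed graph. The goal is to maximize the weight of positive edges inside clusters plus negative edges between clusters. García-Soriano and Miyauchi [GM] proved the best known bounds:

- a 0.7818-approximation algorithm;
- an integrality ratio of at most 0.802 for the standard SDP;
- Unique Games (UG) hardness of every factor above 0.802.

They also showed that the Frieze–Jerrum algorithm [FJ] for Max $k$-Cut has ratio exactly $\alpha_k=1-P_k(-\frac1{k-1})$, with $P_k$ defined below. Matching hardness was known for $k=3$ [H1]. For $k\ge4$ it was open, and known only asymptotically as $k\to\infty$ [KKMO].

**Notation.** Expectations and $L^p$ norms are Gaussian. The normal density and distribution function are $\varphi$ and $\Phi$, and $|\cdot|$ is the Euclidean or Frobenius norm. A *partition* is a measurable $f:\mathbb R^d\to[0,1]^k$ with $\sum_i f_i=1$. Put $p_i=\mathbb Ef_i$ and $q_i=\mathbb E[xf_i]$. Let $f^{(m)}$ be the degree-$m$ Hermite component, $c_m=\|f^{(m)}\|_2^2$, and $T_\rho$ the noise operator. Set
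$$P_f(\rho)=\langle f,T_\rho f\rangle=\sum_m c_m\rho^m .$$
Let $f^*$ be the partition of $\mathbb R^k$ by the largest coordinate, and $P_k=P_{f^*}$. Stars mark quantities belonging to $f^*$.

**Theorem 1.** Every partition, with any number of cells, satisfies
$$P_f(3/4)-\tfrac34P_f(0)\le0.4425 .$$
Hence the standard SDP for MaxAgree has integrality ratio at most **0.795**, and every factor above 0.795 is UG-hard.

This closes more than a third of the gap left in [GM], where the right side was 0.453.

**Theorem 2.** For all sufficiently large $k$, every partition into $k$ cells satisfies
$$P_f(-\tfrac1{k-1})\ge P_k(-\tfrac1{k-1}).$$
Hence every factor above $\alpha_k$ is UG-hard for weighted Max $k$-Cut, so the Frieze–Jerrum ratio is exactly optimal.

The inequality is the case of the standard simplex conjecture [IM] that Max $k$-Cut requires. Its proof also solves the equal-measure propeller problem, which Heilman [H2] lists as open.

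**Theorem 3.** For every $k\ge3$, a partition with $p_1=\dots=p_k=1/k$ satisfies $\sum_i|q_i|^2\le\sum_i|q_i^*|^2$.

We do not improve the ratio 0.7818, and we do not compute the threshold for $k$ in Theorem 2. That theorem uses a recent result of Mulgund [Mu], stated in Section 7. Theorems 1 and 3 do not use it. With the announced proof of the Unique Games Conjecture [O], both hardness results become NP-hardness results.

We repeatedly use the *level-one inequality*: if $0\le f\le1$, then $|\mathbb E[xf]|\le\varphi(\Phi^{-1}(\mathbb Ef))$, with equality only for indicators of halfspaces.

## 2. From the inequalities to hardness

This step follows [GM, §5]. Fix $k\ge 3$, correlations $\rho_\pm\in(-\frac1{k-1},1)$, and weights $w_\pm\ge0$ with sum 1. Put equality constraints of total weight $w_+$ on $\rho_+$-correlated Gaussian pairs in $\mathbb R^d$. Put inequality constraints of total weight $w_-$ on $\rho_-$-correlated pairs. Suppose that, in every dimension, every $k$-labelling has value at most $s$.

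Give $x$ the vector $x/|x|$, and delete constraints whose vectors have inner product below $-\frac1{k-1}$. As $d\to\infty$ the inner products concentrate at $\rho_\pm$, so the deleted weight tends to 0. A fine discretization gives finite instances with optimum at most $s+o(1)$ and basic SDP value at least $c-o(1)$, where
$$c=w_+\tfrac{1+(k-1)\rho_+}{k}+w_-\tfrac{(k-1)(1-\rho_-)}{k}.$$

Raghavendra's theorem [R] then makes it UG-hard to distinguish optimum at least $c-\epsilon$ from optimum at most $s+\epsilon$, for the same predicates. The theorem of Raghavendra and Steurer [RS] gives instances with the same gap, up to $\epsilon$, for the SDP that constrains all pairs of vertices. The standard MaxAgree SDP has at least this SDP value. Allowing more than $k$ clusters raises the optimum by a factor at most $k/(k-1)$ [GM, Lemmas 5.2–5.3].

For MaxAgree take $(\rho_+,\rho_-,w_+)=(\frac34,0,\frac47)$ and let $k\to\infty$. Then $c\to6/7$, Theorem 1 gives $s=4.77/7$, and $s/c\to0.795$.

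For Max $k$-Cut take $w_+=0$ and let $\rho_-\downarrow-\frac1{k-1}$. Then $c\to1$. Since $|P_f'|\le1$ on $[-\frac12,0]$, Theorem 2 gives $s\to\alpha_k$.

It remains to prove the three Gaussian inequalities.

## 3. A dimensional level-one inequality

The bound of [GM] treats every cell as a halfspace. A small halfspace has a larger conditional second moment than the whole space, whereas over a partition these excesses cancel. The next lemma turns that mismatch into a loss. It refines the Bakry–Ledoux gradient estimate [BL] by a maximum principle in the style of Li and Yau [LY].

**Lemma 4.** Let $n=m+1\ge3$ and $f:\mathbb R^n\to[0,1]$, with $\mathbb Ef=\Phi(-z)$. Put
$$\varepsilon=1-\frac{|\mathbb E[xf]|^2}{\varphi(z)^2},\qquad D=z-\frac{\mathbb E[(|x|^2-n)f]}{\varphi(z)} .$$
Then for every $g>0$,
$$D\le mg+\varepsilon\Big(\frac1{2g}+\frac z3+\frac g3(z^2+2)\Big).$$

*Proof.* By approximation, assume that $f$ is smooth, bounded away from 0 and 1, and constant outside a compact set. For $0\le h\le1$ let $v(x,h)=\Phi^{-1}(\mathbb Ef(x+\sqrt hZ))$, with $Z$ standard Gaussian. Set
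$$\xi=\sqrt h\,\nabla v,\quad \omega=|\xi|^2,\quad \varepsilon=1-\omega,\quad N=h\nabla^2v,\quad X=-\operatorname{tr}N,\quad D=X-v\varepsilon .$$
At $(0,1)$ we have $v=-z$, and $\varepsilon,D$ are as in the statement. The level-one inequality gives $\varepsilon>0$ everywhere.

Let $L=h(\frac12\Delta-v\nabla v\cdot\nabla-\partial_h)$. Differentiating $\partial_hv=\frac12\Delta v-\frac12v|\nabla v|^2$ gives
$$Lv=-\tfrac12\omega v,\qquad L\varepsilon=\omega\varepsilon-|N|^2,\qquad LX=(\tfrac\omega2-1)X-2\xi^TN\xi-v|N|^2 .$$
It follows that $LD=\frac\omega2D-X$.

Put $A(g,v)=\frac1{2g}-\frac v3+\frac g3(v^2+2)>0$ and $\Xi=D-A\varepsilon-mg$. Then $\Xi\le X-\frac{\varepsilon}{6g}-mg$. Moreover $(X,\varepsilon)\to(0,1)$ uniformly as $h\to0$ or $|x|\to\infty$. So $\{\Xi\ge0\}$ is compact in $\mathbb R^n\times(0,1]\times(0,\infty)$.

Suppose this set is nonempty, and take a point $(x_0,h_0,g_0)$ in it with $h_0$ minimal. There $\Xi=\partial_g\Xi=0$. With $\zeta=gv$ and $\eta=\frac43g^2$ evaluated at this point, these equations give
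$$2mg^2=\varepsilon(1-\tfrac23\zeta^2-\eta),\qquad X=\varepsilon(\tfrac1g+\tfrac23v).$$
Thus $\zeta^2<\frac32$ and $4g^2\le\varepsilon$, so $\eta\le\varepsilon/3$. Also
$$AX-m=\varepsilon(\tfrac43+\tfrac49\zeta)+\tfrac29(2+\zeta)\varepsilon v^2\ge\varepsilon(\tfrac43+\tfrac49\zeta)+\tfrac89(2+\zeta)\zeta^2. \tag{1}$$

Near the point, substitute $g=g_0+\eta\,(v-v(x_0,h_0))$. The resulting function of $(x,h)$ is nonpositive for $h\le h_0$, so $L\Xi\le0$ at $(x_0,h_0)$. The total $v$-derivatives of $A$ there are
$$A'=-1+\tfrac23\zeta+\tfrac49\zeta^2+\tfrac23\eta,\qquad A''=\tfrac g9(22+16\zeta).$$
Write $\xi=\sqrt\omega\,e$ with $|e|=1$, and let $\nu=e^TNe$. Using $m=-\varepsilon\,\partial_gA$, the chain rule gives
$$L\Xi=-X+A|N|^2+2\omega A'\nu-\tfrac12\omega\varepsilon(\tfrac43g+A'').$$
Now $A|N|^2\ge A\nu^2+A(X+\nu)^2/m\ge A\nu^2+2(X+\nu)-m/A$. Minimizing over $\nu$ gives $A\,L\Xi\ge AX-m-R$, where
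$$R=(1+\omega A')^2+\tfrac{\omega\varepsilon}{18}(17+8\zeta)(1-\tfrac23\zeta+\tfrac23\zeta^2+\eta).$$

Let $\varepsilon'=\varepsilon+\frac23\omega\eta\le\varepsilon(1+\frac29\omega)$, and note that $\omega\varepsilon\le\frac14$. Then $R=R_0+R_1\zeta+R_2\zeta^2$, with
$$\begin{aligned}
R_0&=\varepsilon'^2+\tfrac{17}{18}\omega\varepsilon(1+\eta)\le\varepsilon(1+\tfrac56\omega\varepsilon)\le\tfrac{29}{24}\varepsilon,\\
R_1&=\omega[\tfrac43\varepsilon'+\varepsilon(\tfrac49\eta-\tfrac5{27})]\in[0,\tfrac{13}9\omega\varepsilon],\\
R_2&=\tfrac49\omega^2(1+\tfrac23\zeta)^2+\tfrac89\omega\varepsilon'+\omega\varepsilon(\tfrac13+\tfrac8{27}\zeta).
\end{aligned}$$
For $\zeta^2<\frac32$ we have $\frac89(2+\zeta)-R_2\ge\frac{317}{324}+\frac29\zeta-\frac{16}{81}\zeta^2>\frac25$. The number $b=\frac49\varepsilon-R_1$ lies in $[-\omega\varepsilon,\frac49\varepsilon]$. Since $\omega^2\varepsilon\le\frac4{27}$, it satisfies $b^2\le\frac{16}{81}\varepsilon$. By (1),
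$$A\,L\Xi\ge\tfrac\varepsilon8+b\zeta+\tfrac25\zeta^2\ge\varepsilon(\tfrac18-\tfrac{10}{81})>0,$$
a contradiction. ∎

## 4. Improving Borell's bound for partitions

Let $\Lambda_r(p)$ be the noise stability at correlation $r$ of a halfspace of measure $p$, and $\Lambda=\Lambda_{3/4}$. With $p=\Phi(-z)$, define
$$G(p)=(0.01878z-0.00421)\varphi(z)-0.000831 .$$
Put $G_k=\frac3{k-2}G$ for $k\ge5$, and $G_k=G+0.0019\,\varphi(z)$ for $k\le4$.

**Proposition 5.** A partition into $k\ge2$ cells of positive measure satisfies
$$P_f(3/4)\le\sum_i\big(\Lambda(p_i)-G_k(p_i)\big).$$

We first fix parameters depending on $\tau\in[2,7]$. Let $\theta=0.97$ for $\tau\le4.8$ and $\theta=0.93$ otherwise. Set
$$\kappa=0.036\,\tau,\qquad \nu=\max\big(\tfrac6{5\tau},\tfrac14\big),\qquad c=\kappa^2/\theta,$$
$$a=\frac{\sqrt\tau}{1+\tau}\int_2^\tau\frac{\kappa(u)}{\sqrt u}\,du,\qquad \beta=\frac34\sqrt{\frac\tau{1+\tau}}\int_2^\tau\frac{c(u)(1-\nu(u))}{\sqrt{u(1+u)}}\,du .$$

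**Lemma 6.** For all real $z$, with $y=z^2/2$,
$$\theta e^{-\nu y}+\tfrac{\kappa z}3+\tfrac c3(1+y)e^{\nu y}\le e^{-y/\tau}+az-\beta+\tfrac32c\,(1-\nu+\nu e^y-e^{\nu y}).$$

*Proof.* Since $c(u)\le c(\tau)u^2/\tau^2$ for $u\le\tau$, we have $\beta\le\frac34\cdot\frac34\cdot\frac78\cdot\frac c2<\frac c4$. Also
$$a-\kappa/3=0.012(\tau-2-j),\qquad j=\frac{2\sqrt{8\tau}-2}{1+\tau}\in[1.62,2].$$
With $r=0.012\max(4-\tau,\tau-3.62)$, it therefore suffices to prove
$$cU(y)+r|z|\le e^{-y/\tau}-\theta e^{-\nu y},\tag{2}$$
where $U=\frac14+\frac{11+2y}6e^{\nu y}-\frac32(1-\nu+\nu e^y)$.

For $i\ge1$ the coefficient of $y^i/i!$ in $U$ is $\frac{11}6\nu^i+\frac i3\nu^{i-1}-\frac32\nu$. This is convex in $\nu$, and negative for $i\ge3$. Evaluating at $\nu=\frac14,\frac25,\frac35$ gives $U\le U_1$ for $\tau\le3$ and $U\le U_2$ for $\tau\ge3$, where
$$\begin{aligned}U_1&=.584+.534y+.08y^2-.024y^3-.0156y^4-.0044y^5-.00079y^6,\\ U_2&=.584+.47y-.047y^3-.014y^4 .\end{aligned}$$

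Bound $U$ and $|z|$ above by the piecewise linear functions with the node values in the table. For the second piece of $U_1$, use its tangent at $2.25$. For that of $U_2$, use $U_2\le1.4-.21y$.

| $\tau$ | nodes $y$ | bound on $U$ | bound on $\lvert z\rvert$ | left side of (2) ≤ | right side ≥ |
|---|---|---|---|---|---|
| $[2,3]$ | 0, 1.5, 3 | .59, 1.93, .40 | 1, 1.84, 2.45 | .028, .055, .061 | .03, .06, .0627 |
| $[3,4.8]$ | 0, 1.2, 4 | .59, 1.16, .56 | .71, 1.6, 3 | .029, .059, .06 | .03, .06, .06 |
| $4.8^+$ | same | same | same | .03, .06, .061 | .07, .088, .087 |
| $7$ | same | same | same | .0691, .145, .16 | .07, .147, .183 |

In each of the three ranges of $\tau$ the bound on the left is convex in $\tau$, so it is evaluated at the endpoints.

For $\tau\le4.8$ the right side is $w(y/\tau)$, where $w(s)=e^{-s}-.97e^{-1.2s}$. This function is concave on $[0,\frac32]$, with $w(\frac14)>.06$ and $w(1)>w(\frac32)>.0627$.

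For $\tau>4.8$ the right side is at least $e^{-y/4}(.07+(\frac14-\frac1\tau)y)$. This is concave in $\tau$, and concave in $y\in[0,4]$. So the table proves (2) up to the last node.

For $\tau\ge3$ and $y\ge4$ we have $U_2\le-y\le-|z|$ and $r\le c$, so the left side of (2) is nonpositive.

For $\tau\le3$ and $y=3+s$ with $s\ge0$, we have $U_1\le-.65-4.2s-3.1s^2$ and $|z|\le2.45+.41s$. The left side is then at most
$$.0554-.0125s-.0165s^2<.0627(1-s/2).$$
The right side is at least $.0627e^{-s/2}$, because $e^tw(t)$ increases. ∎

*Proof of Proposition 5.* We use Eldan's martingale [E]. Let $W_t$ be Brownian motion. For $0\le t\le\frac34$ consider the partition $x\mapsto f(W_t+\sqrt{1-t}\,x)$. Write $S_i=\Phi(-z_i)$ for its means and $q_i(t)$ for its first moments. Put $\varepsilon_i=1-|q_i(t)|^2/\varphi(z_i)^2$ and $y_i=z_i^2/2$. Then $dS_i=q_i(t)\cdot dW_t/\sqrt{1-t}$.

Let $\tau=7-8t$ and $\langle F\rangle_\tau=(2\pi)^{-1/2}\,\mathbb E\sum_i\varphi(z_i)F_i$. As functions of $S$, we have $\varphi''=-1/\varphi$ and $(z\varphi)''=-2z/\varphi$. So Itô's formula gives
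$$\frac d{d\tau}\frac{\langle z\rangle}{1+\tau}=-\frac{\langle\varepsilon z\rangle}{(1+\tau)^2},\qquad \frac d{d\tau}\frac{\langle1\rangle}{\sqrt{1+\tau}}=-\frac{\langle\varepsilon\rangle}{2(1+\tau)^{3/2}}. \tag{3}$$
For $r=(\frac34-t)/(1-t)$ one has $\Lambda_r'=2\Phi(-z/\sqrt\tau)$ and $\partial_t\Lambda_r=-\varphi^2\Lambda_r''/(2-2t)$. Applying Itô's formula to $\Lambda_r(S_i)$ gives
$$\sum_i\Lambda(p_i)-P_f(3/4)=\int_1^7\langle\varepsilon e^{-y/\tau}\rangle\frac{d\tau}{\sqrt\tau(1+\tau)}. \tag{4}$$

The $q_i(t)$ sum to zero. After adding dummy variables if needed, they therefore lie in a subspace of dimension $n=\max(3,k-1)$. Average each cell over the orthogonal complement. This preserves $z_i$ and $\varepsilon_i$. Because the cells sum to 1, the quantities $D_i$ of Lemma 4 satisfy $\sum\varphi(z_i)D_i=\sum\varphi(z_i)z_i$.

Let $k\ge5$ and $\vartheta=3/m\le1$, where $m=k-2$. Apply Lemma 4 with $g=\vartheta\kappa e^{\nu y}/(2\theta)$:
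$$\vartheta\kappa D\le\tfrac32\vartheta ce^{\nu y}+\varepsilon\big[\theta e^{-\nu y}+\vartheta\tfrac{\kappa z}3+\vartheta^2\tfrac c3(1+y)e^{\nu y}\big].$$
Now use $\theta e^{-\nu y}\le e^{-y/\tau}$ and Lemma 6. The last term in that lemma is nonnegative and $\varepsilon\le1$, so
$$\varepsilon e^{-y/\tau}\ge\vartheta\big[\kappa D-a\varepsilon z+\beta\varepsilon-\tfrac32c(1-\nu+\nu e^y)\big]. \tag{5}$$

Insert (5) into (4) on $[2,7]$ and replace $\langle D\rangle$ by $\langle z\rangle$. Integrate by parts using (3). By the definitions of $a$ and $\beta$, the terms containing $\varepsilon$ cancel. So (4) is at least $\vartheta\,(I_1\langle z\rangle_7-I_2\langle1\rangle_7-I_3k/2\pi)$, where
$$\begin{aligned}I_1&=\tfrac18\int_2^7\frac\kappa{\sqrt\tau}\,d\tau=.003(7^{3/2}-2^{3/2}),\\ I_2&=\tfrac3{2\sqrt8}\int_2^7\frac{c(1-\nu)}{\sqrt{\tau(1+\tau)}}\,d\tau<.01054,\\ I_3&=\tfrac32\int_2^7\frac{c\nu}{\sqrt\tau(1+\tau)}\,d\tau<.005219 .\end{aligned}$$
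For $I_2$, apply Jensen's inequality to $\sqrt{\tau/(1+\tau)}$ on each side of $4.8$. The integral $I_3$ is elementary. Since $I_1/\sqrt{2\pi}=.0187804\ldots$ and $|z\varphi(z)|<\frac14$, this proves the claim for $k\ge5$.

For $k\le4$ take $m=2$ and $\vartheta=1$. The right side of (5) gains $c/2$. By (3), $\langle1\rangle_\tau\ge\sqrt{(1+\tau)/8}\,\langle1\rangle_7$. So the bound gains at least $.0048\langle1\rangle_7\ge.0019\sum_i\varphi(\Phi^{-1}(p_i))$. ∎

## 5. Proof of Theorem 1

Let $M=T_{3/4}-\frac34T_0$ and $J(f)=\langle f,Mf\rangle$. All numerical values of $\Lambda$ below come from the bound in [GM, §5.4.3]:
$$\Lambda(\Phi(-z))\le\Phi(-z)-\frac\alpha{2\pi}\exp\Big(-\frac{z^2}{\sqrt7\,\alpha}\Big),\qquad\alpha=\arccos\tfrac34 .$$

**Supporting lines.** Let $\psi(p)=.015p$ on $[.02,.04]$, and $\psi=0$ elsewhere. For each $\Gamma$ in the table put $B(p)=\Lambda(p)-\frac34p^2-\Gamma(p)$. We claim that $B+\psi\le\ell$ on $[.02,1]$.

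| $\Gamma$ | $z_0$ | tangent to $B$ at $\Phi(-z_0)$ ≤ | $B+\psi$ at .02, .04 ≤ | $\ell(p)$ |
|---|---|---|---|---|
| $0$ | .95 | $.46297p-.001825$ | .00733, .0163 | $.463p-.00182$ |
| $\frac34G$ | .83 | $.45585p-.002390$ | .00671, .0151 | $.4559p-.00239$ |
| $G$ | .79 | $.45350p-.002483$ | .00650, .0147 | $.4535p-.00248$ |
| $G_4$ | .67 | $.43485p+.001290$ | .00641, .0145 | $.435p+.0013$ |

To see this, note that $\Lambda''=\frac2{\sqrt7}e^{3z^2/7}$ and $-G''=(.03756z-.00421)/\varphi(z)$. For $G_4$, replace $.00421$ by $.00231$. In every row $B''$ increases with $z\ge0$, is negative at $z_0$, and is positive for $p\le.04$. So $B$ is convex and then concave on $(0,\frac12]$, and the table proves the claim on $[.02,\frac12]$.

For $p\ge\frac12$, convexity gives $\Lambda(p)\le1.23p-.23$. Also $-\Gamma\le.0071$. Hence $B(p)\le.435p-.012\le\ell(p)$.

**Removing small cells.** Merging cells $i$ and $j$ changes $J$ by $2\langle f_i,Mf_j\rangle$. So we may assume that all these numbers are nonpositive.

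Among cells of measure below $.02$, repeatedly merge an inclusion-minimal family of total measure $p\ge.02$. Each member has measure above $p-.02$. Thus $p<.04$, and the merge lowers $J$ by at most $\frac34(.02p)=\psi(p)$.

We end with $k$ cells of measure at least $.02$, and leftover cells of total measure below $.02$. Merge each leftover cell into one of the $k$ others, independently and uniformly at random. By the sign assumption, the expected change in $J$ is at least $\frac2k\sum_j\langle f_j,M(1-f_j)\rangle$, summed over leftover cells. By Borell's inequality and convexity of $\Lambda(p)-\frac34p^2$ on $[0,.02]$,
$$\langle f_j,M(1-f_j)\rangle\ge\tfrac14p_j-\Lambda(p_j)+\tfrac34p_j^2\ge-.102\,p_j .$$
So this step costs at most $.0041/k$ in expectation.

The last merge could push a grouped cell above measure $.04$ and lose its allowance $\psi$. To cover this, extend $\psi$ by the constant $.0006$ on $[.04,.06]$. Every grouped cell ends in $[.02,.06]$, where $\psi$ is now nondecreasing. In each row $B$ is still convex on $(0,.06]$. At $p=.06$ we have $\Lambda\le.0276$ and $G\ge.0021$, so $B+\psi\le.0255-\Gamma\le\ell$ there. Thus $B+\psi\le\ell$ still holds on $[.02,1]$.

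If $k=1$, then $J<.26$. Otherwise Proposition 5 gives, for the final measures $p_i$ of some outcome,
$$J\le\sum_{i=1}^k\big(\Lambda(p_i)-\tfrac34p_i^2-G_k(p_i)+\psi(p_i)\big)+\frac{.0041}k .$$

- For $k\le4$, this is at most $.435+.0013k+.0041/k<.4413$.
- For $k=5$, it is at most $.4411+.00082$.
- For $k=m+2\ge6$, combine the first two lines with weights $1-4/m$ and $4/m$. The sum is at most $.45708-.00182m-.03296/m<.4416$ by AM–GM, and $.0041/k<.0007$.

In all cases $J<.4425$. ∎

## 6. An edge-length inequality and Theorem 3

Let $p$ be a positive probability vector. Choose $a$ so that $f^*(x+a)$ has measures $p$. Let $A_{ij}(p)$ be the Gaussian area of the interface between its cells $i$ and $j$.

**Proposition 7.** Let $k\ge 3$. For every partition with measures $p$, and all vectors $z_1,\dots,z_k$,
$$\sum_iz_i\cdot q_i\le\sum_{i<j}A_{ij}(p)\,|z_i-z_j| .$$

We show that the maximum of the left side is concave in the edge lengths. This amounts to stability of flat partitions for a weighted perimeter. Milman and Xu [MX] proved such stability for unweighted perimeter. Our proof uses Hörmander's $L^2$ method and a hyperbolic inequality of Alexandrov type.

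Let $\partial_j^*=x_j-\partial_j$. For an antisymmetric matrix field $B$ on $\mathbb R^n$, put $(\partial^*B)_i=\sum_j\partial_j^*B_{ij}$. Call $w$ *admissible* if $w=\partial^*B_0$ for a smooth, compactly supported, antisymmetric $B_0$.

**Lemma 8.** Let $S$ be a smooth, uniformly positive definite Hessian, with $S$ and $\nabla S$ bounded. For admissible $w$ there is an antisymmetric $B\in L^2$ with
$$\partial^*B=w,\qquad \mathbb E\operatorname{tr}(B^TSB)\le\mathbb E[w^TSw].$$

*Proof.* First take any smooth, compactly supported, antisymmetric $B$. The tensor $\nabla S$ is totally symmetric, and $[\partial_j,\partial_l^*]=\delta_{jl}$. Two integrations by parts give
$$\mathbb E[(\partial^*B)^TS\,\partial^*B]=\mathbb E\operatorname{tr}(B^TSB)+\mathbb E\sum S_{ir}\,\partial_lB_{ij}\,\partial_jB_{rl}.$$
At a point, diagonalize $S$, with eigenvalues $s_i$. The terms with $j=l$ in the last sum are nonnegative. The other nonzero terms group by triples of distinct indices. The triple $\{1,2,3\}$ contributes $-2Q(b)$, where
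$$b=(\partial_1B_{23},\partial_2B_{31},\partial_3B_{12}),\qquad Q(b)=s_1b_2b_3+s_2b_1b_3+s_3b_1b_2 .$$
The form $Q$ has signature $(+,-,-)$ and is positive at $(1,1,1)$. So the reverse Cauchy–Schwarz inequality gives
$$Q(b)\le\frac{[(s_2+s_3)b_1+(s_1+s_3)b_2+(s_1+s_2)b_3]^2}{4(s_1+s_2+s_3)} .$$
The bracket is a component of $\mathcal TB$, the total antisymmetrization of $\partial_l(SB)_{ij}$. Therefore
$$\mathbb E\operatorname{tr}(B^TSB)\le\mathbb E[(\partial^*B)^TS\,\partial^*B]+C\,\mathbb E|\mathcal TB|^2 .$$
By cutoffs and Friedrichs' mollification lemma, this extends to all $B\in L^2$ with $\partial^*B,\mathcal TB\in L^2$.

Now let $B$ minimize $\mathbb E\operatorname{tr}(B^TSB)$ subject to $\partial^*B=w$. For a totally antisymmetric test tensor $C$, adding $\sum_l\partial_l^*C_{ijl}$ to $B_{ij}$ preserves the constraint. Hence $\mathcal TB=0$, and the lemma follows. ∎

*Proof of Proposition 7.* The left side is at most
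$$h(z)=\inf_b\Big(\mathbb E\max_i(z_i\cdot x+b_i)-b\cdot p\Big).$$
This is continuous in $z$ and depends only on the distances $|z_i-z_j|$.

Put $\ell_{ij}(t)=(1-t)\sqrt2+t|z_i-z_j|$. Euclidean distances and their squares are conditionally negative definite. Expanding $\ell_{ij}(t)^2$ therefore shows that, for $t<1$, these are the edge lengths of a nondegenerate centred simplex $z(t)$ in $\mathbb R^{k-1}$. We choose it smoothly in $t$.

The minimizer $b(t)$ is unique up to constants and smooth. Its argmax cells have measures $p$. Let $\sigma_{ij}$ be Gaussian surface measure on their interfaces, with mass $A_{ij}$, and let $n_{ij}=(z_i-z_j)/\ell_{ij}$. By the divergence theorem, cell $i$ has first moment $\sum_jA_{ij}n_{ij}$. Hence
$$h=\sum_{i<j}A_{ij}\ell_{ij},\qquad \dot h=\sum_{i<j}A_{ij}\dot\ell_{ij}.$$
The claim follows from $h(1)\le h(0)+\dot h(0)$, so it suffices to show $\ddot h\le0$.

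Write $\dot z_i=Hz_i$, and let $v_{ij}$ be the component of $Hn_{ij}$ orthogonal to $n_{ij}$. The normal velocity of an interface is $\phi_{ij}=Hn_{ij}\cdot x+(\dot b_i-\dot b_j)/\ell_{ij}$. Since $\ddot\ell_{ij}=0$, we have $n_{ij}\cdot(\ddot z_i-\ddot z_j)=-\ell_{ij}|v_{ij}|^2$. Thus
$$\ddot h=\|\phi\|^2-V,\qquad V=\sum_{i<j}\ell_{ij}A_{ij}|v_{ij}|^2,$$
where the norm is that of $\mathcal H=\bigoplus_{i<j}L^2(\ell_{ij}\sigma_{ij})$.

Let $\mathcal C\subset\mathcal H$ consist of the constant families $((a_i-a_j)/\ell_{ij})$. The measures are fixed, so $\phi\perp\mathcal C$. For admissible $w$ put $\bar w=(n_{ij}\cdot w)\in\mathcal H$. The divergence theorem gives $\bar w\perp\mathcal C$.

Conversely, suppose $\psi\in\mathcal H$ is orthogonal to every $\bar w$. Then the vector measure with density $\ell_{ij}\psi_{ij}n_{ij}$ against Euclidean area on the interfaces is curl-free. It is therefore the gradient of a function constant on each cell, so $\psi\in\mathcal C$. Thus $\phi$ lies in the closure of the $\bar w$. It remains to show that $\langle\phi,\bar w\rangle\le\sqrt V\|\bar w\|$.

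Mollify the distributional Hessian of $\max_i(z_i\cdot x+b_i)$ at scale $\epsilon$ and add $\epsilon I$. This gives
$$S=\sum_{i<j}\ell_{ij}m_{ij}(x)\,n_{ij}n_{ij}^T+\epsilon I,$$
where $m_{ij}\ge0$ is mollified Euclidean area. Take $B$ from Lemma 8. Integrate by parts, use $B^Tn_{ij}\perp n_{ij}$, and apply Cauchy–Schwarz:
$$\mathbb E[w^TSH^Tx]=\mathbb E\operatorname{tr}(B^TSH^T)\le\mathbb E[w^TSw]^{1/2}\Big(\sum_{i<j}\ell_{ij}|v_{ij}|^2\,\mathbb Em_{ij}+\epsilon|H|^2\Big)^{1/2}.$$
As $\epsilon\to0$ this becomes the required inequality. ∎

*Proof of Theorem 3.* Let $\Pi$ be the projection onto $\mathbf 1^\perp$ and $\lambda=\mathbb E\max_ix_i/(k-1)$. Then $q_i^*=\lambda\Pi e_i$. For uniform $p$, every $A_{ij}$ equals $A=\sqrt2\lambda/k$. For any partition, $\sum q_i=0$ gives $\sum_{i<j}|q_i-q_j|^2=kc_1$, and so
$$\mathcal E:=\frac1k\sum_{i<j}\big(|q_i-q_j|-\sqrt2\lambda\big)^2=c_1+c_1^*-2A\sum_{i<j}|q_i-q_j|. \tag{6}$$
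For uniform $p$, Proposition 7 with $z_i=q_i$ gives $0\le\mathcal E\le c_1^*-c_1$. ∎

## 7. Proof of Theorem 2

We use **Mulgund's theorem** [Mu]: let $X$ be a centred Gaussian vector in $\mathbb R^k$ with unit variances, and let $X^*$ be the one with all correlations $-\frac1{k-1}$. Then $\max_iX_i^*$ stochastically dominates $\max_iX_i$.

Put $\eta=\frac1{k-1}$ and $\|v\|_\star^2=\sum_m3^{-m}\|v^{(m)}\|_2^2$. Throughout, $k$ is large, and $\tilde O$ hides fixed powers of $\log k$. Note that $1/k\le|q_i^*|\le\lambda=\tilde O(1/k)$.

Let $f^0$ satisfy $P_{f^0}(-\eta)\le P_k(-\eta)$. We prove the reverse inequality. Add dummy variables, and let $x\in\mathbb R^k$ denote the first $k$ coordinates. Rotate $f^0$ so that its degree-one part is as close as possible to that of $f^*$. With $\Omega=\{\|x\|_\infty\le\log k\}$, set
$$g=(f^0-f^*)1_\Omega,\qquad h=(f^0-f^*)1_{\Omega^c},\qquad f=f^*+g .$$
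Below, $p_i,q_i,c_m,\mathcal E$ refer to the partition $f$. Define
$$\delta_i=p_i-\tfrac1k,\qquad \Delta=c_1^*-c_1+(k-1)|\delta|^2,\qquad \mathcal M=\mathbb E[\max_ix_i-f\cdot x].$$

**Step 1: estimates for the simplex.** Let
$$F_i(a)=\mathbb Ef_i^*(x+a)=\int\varphi(t-a_i)\prod_{j\ne i}\Phi(t-a_j)\,dt .$$
The interface areas are $A_{ij}=-\sqrt2\,\partial_jF_i$. Suppose $\|a\|_\infty\le k^{-1/3}$. Then derivatives of order at most 4, in directions of sup-norm at most 1, are $\tilde O(1/k)$ for $F_i$ and $\tilde O(1/k^2)$ for $A_{ij}$.

Indeed, write the product of the $\Phi$'s as $e^{-Y}$. Since $|\Phi^{(r)}(t)|\le C(1+|t|)^r\,\Phi(t)\,|\log\Phi(t)|$ for $1\le r\le 4$, differentiation costs a factor $C(1+|t|)^4(1+Y)^4$. The range $|t|>\log k$ is negligible. On the rest, with $s=1-\Phi(t)$, each factor $\varphi$ is $\tilde O(s)$, and $(1+Y)^4e^{-Y}\le Ce^{-ks/4}$. Maximizing over $s$ proves the bounds.

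Next, $T_\rho f^*(x)=F(\rho'x)$ with $\rho'=\rho/\sqrt{1-\rho^2}$. Let $x^s$ run along the segment between $x$ and its image under swapping coordinates $i$ and $j$. By symmetry,
$$T_\rho f_i^*-T_\rho f_j^*=(x_i-x_j)\,\rho'\int_0^1(\partial_i-\partial_j)F_i(\rho'x^s)\,ds. \tag{7}$$
Let $u=T_{-\eta}f^*$, and let $r$ be its part of degree at least 3. Taylor's theorem in $\rho$, applied to (7), gives $|r_i-r_j|\le\tilde O(k^{-4})|x_i-x_j|$ on $\Omega$. Hence
$$|\langle g,r\rangle|\le\tilde O(k^{-4})\,\mathcal M. \tag{8}$$

For arbitrary $a$, restrict the integral for $-\partial_jF_i$ to $t\in\|a\|_\infty+\sqrt{2\log k}+[0,1]$. This shows that $(\partial_i-\partial_j)F_i(a)\ge C^{-1}k^{-6}e^{-12\|a\|_\infty^2}$. So (7) also gives
$$u_j-u_i\ge k^{-8}e^{-\|x\|_\infty^2/k}(x_i-x_j)\quad\text{whenever }x_i\ge x_j. \tag{9}$$

**Step 2: the measures are nearly equal.** Moving mass from large cells to small ones balances $f$. By the level-one inequality this changes $q_i$ by $\tilde O(|\delta_i|+k^{-3})$. So Theorem 3 gives $\sqrt{c_1}\le\sqrt{c_1^*}+\tilde O(|\delta|+k^{-5/2})$.

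The set $\Omega^c$ has superpolynomially small measure, and $c_1^*,c_2^*=\tilde O(1/k)$; for $c_2^*$ see Step 4. The assumption on $f^0$ therefore implies $|\delta|^2\le\eta(c_1-c_1^*)+\tilde O(k^{-3})$. Together these bounds give $|\delta|=\tilde O(k^{-3/2})$. In particular $p_i\le2/k$ and $|q_i|=\tilde O(1/k)$.

**Step 3: degree one.** We have $DF(0)=\lambda\Pi$. By Step 1, the map $a\mapsto a+(p-F(a))/\lambda$ is a sup-norm contraction on $\{a\perp\mathbf1:\|a\|_\infty\le k^{-1/3}\}$. Its fixed point satisfies $\|a\|_\infty\le2k|\delta|$ and $a_i=\delta_i/\lambda+\tilde O(k^2|\delta|^2)$.

By symmetry, the linear term of $A_{ij}$ in $a\perp\mathbf 1$ is a multiple of $a_i+a_j$. Hence
$$|A_{ij}(p)-A|\le\tilde O\big((|\delta_i|+|\delta_j|)/k+|\delta|^2\big),\qquad\sum_{i<j}(A_{ij}(p)-A)^2\le\tilde O(|\delta|^2/k).$$
Also $\sqrt2\sum_{i<j}A_{ij}(p)=\mathbb E[x\cdot f^*(x+a)]\le\mathbb E\max_ix_i$, so $\sum_{i<j}(A_{ij}(p)-A)\le0$. Proposition 7 and (6) now give $\mathcal E\le c_1^*-c_1+\tilde O(|\delta|)\sqrt{\mathcal E}$. Therefore $\mathcal E\le2\Delta$, and in particular $\Delta\ge0$.

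Let $Q$ have rows $q_i$. Put $D_{ij}=|q_i-q_j|^2-2\lambda^2$ for $i\ne j$, and $D_{ii}=0$. Then
$$QQ^T-\lambda^2\Pi=-\tfrac12\Pi D\Pi,\qquad|D|^2=\tilde O(\Delta/k).$$
The diagonal of $\frac12\Pi D\Pi$ has squared norm at most $|D|^2/k$. Consequently
$$\sum_i(|q_i|-|q_i^*|)^2=\tilde O(\Delta),\qquad|(QQ^T)^{1/2}-\lambda\Pi|^2=\tilde O(k\Delta). \tag{10}$$
By polar decomposition and our choice of rotation, $\|g^{(1)}\|_2\le2\|h^{(1)}\|_2+\tilde O(\sqrt{k\Delta})$. Expanding the square gives $2\lambda\mathcal M=c_1^*-c_1+\|g^{(1)}\|_2^2$. Thus
$$\mathcal M+k\|g^{(1)}\|_2^2\le\tilde O(k^2\Delta)+O(k)\|h\|_\star^2. \tag{11}$$

**Step 4: degree two.** Let $\theta_i=q_i/|q_i|$, taking $\theta_i=\theta_i^*$ if $q_i=0$. Let $Z$ be the full Gaussian vector, $X_i=\theta_i\cdot Z$, and $M_i=\mathbb E[f_i(ZZ^T-I)]$. Then $c_2=\frac12\sum|M_i|^2$ and $\sum M_i=0$. Put
$$S=\sum_i\theta_i^TM_i\theta_i=\sum_i\mathbb E[f_iX_i^2]-1 .$$

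Apply Cauchy–Schwarz against the matrices $\theta_i\theta_i^T-\frac1k\sum_j\theta_j\theta_j^T$. The $\theta_i$ span at most $k-1$ dimensions, so these matrices have total squared norm at most $N=k-\frac k{k-1}$. Hence $c_2\ge S^2/(2N)$. For $f^*$ equality holds by symmetry. It follows that
$$c_2-c_2^*\ge S^*(S-S^*)/N,\qquad 0<S^*=O(\log k).$$

Let $R=3\log k$ and $\chi(t)=(t-R)_+^2$. The function $2Rt-t^2+\chi(t)$ is nondecreasing. Mulgund's theorem therefore gives
$$S-S^*\ge-2R\sum_i(|q_i^*|-|q_i|)+\sum_i\mathbb E[f_i\chi(X_i)-f_i^*\chi(X_i^*)].$$
The first sum equals $\big(c_1^*-c_1+\sum(|q_i|-|q_i^*|)^2\big)/(2|q_1^*|)$. By (10) it is at most $\tilde O(k\Delta)$.

For the second sum, bound $\chi$ below by its tangent at $X_i^*$. Wherever $X_i^*>R$ we are outside $\Omega$, so $f=f^*$. By symmetry $\mathbb E[f_i^*\chi'(X_i^*)Z]=b\,\theta_i^*$, where $0\le b\le k^{-20}$. So the second sum is at least $-\frac b2\sum|\theta_i-\theta_i^*|^2\ge-2bk^2\|g^{(1)}\|_2^2$. With (11),
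$$c_2-c_2^*\ge-\tilde O(\Delta)-\|h\|_\star^2. \tag{12}$$

**Step 5: a boundary estimate.** Let $m_i=\max_{j\ne i}x_j$. Suppose that $|v|\le1$, and that $w>0$ does not depend on $x_i$. We claim that
$$\|v\|_\star^2\le C\,\|1/w\|_2\;\mathbb E\big[|v|\,|x_i-m_i|\,e^{-x_i^2/8}w\big]. \tag{13}$$

Fix the other variables, and let $\alpha$ be the $\star$-norm of $v$ in $s=x_i$ alone. Mehler's formula gives $\alpha\le C\int|v|e^{-3s^2/8}ds$. On every unit interval, $(\int|v|)^2\le4\int|v||s-m_i|$. Summing over intervals with Cauchy–Schwarz gives $\alpha^2\le C\int|v||s-m_i|e^{-5s^2/8}ds$. Minkowski's inequality and hypercontractivity in the other variables give $\|v\|_\star\le\|\alpha\|_{4/3}$. Hölder's inequality now proves (13).

Every partition $f'$ satisfies, pointwise,
$$\sum_i|f'_i-f_i^*|\,|x_i-m_i|\le2(\max_ix_i-f'\cdot x).$$

Apply (13) to $h_i$ with $w=\exp(-\max_{j\ne i}x_j^2/8)$, for which $\|1/w\|_2=O(\sqrt k)$. Off $\Omega$ we have $e^{-x_i^2/8}w\le e^{-(\log k)^2/16}e^{-\|x\|_\infty^2/k}$. So (9) gives
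$$\|h\|_\star^2\le k^{-10}\langle h,u\rangle. \tag{14}$$

Split $g_i$ according to whether $|x_i-m_i|\le1$. To the first part apply (13) with $w=e^{m_i^2/16}$, for which $\|1/w\|_2=O(k^{-1/16})$. For the second part $v$, hypercontractivity gives $\|v\|_\star^2\le\|v\|_1^{3/2}\le\sqrt{3/k}\;\mathbb E[|g_i||x_i-m_i|]$. Hence
$$\|g\|_\star^2=O(k^{-1/16})\,\mathcal M. \tag{15}$$

**Step 6: conclusion.** Degrees 0 and 1 contribute exactly $\eta\Delta$ to $P_f(-\eta)-P_k(-\eta)$. Thus
$$P_f(-\eta)-P_k(-\eta)\ge\eta\Delta+\eta^2(c_2-c_2^*)+2\langle g,r\rangle-27\eta^3\|g\|_\star^2 .$$
Since $2\|g\|_\star\|h\|_\star\le k^{-3}\|g\|_\star^2+k^3\|h\|_\star^2$, we also have
$$P_{f^0}(-\eta)-P_f(-\eta)\ge2\langle h,u\rangle-k^{-3}\|g\|_\star^2-(k^3+1)\|h\|_\star^2 .$$
Add these inequalities and use (8), (11), (12) and (15):
$$P_{f^0}(-\eta)-P_k(-\eta)\ge\big(\eta-\tilde O(k^{-17/16})\big)\Delta+2\langle h,u\rangle-2k^3\|h\|_\star^2 .$$
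For large $k$ the right side is nonnegative, by (14). ∎
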